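\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\newcommand{\Hnm}{G_{n,m}^H}
\newcommand{\cut}[1]{\| #1 \|_\square}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\bl}{\boldsymbol{\ell}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A sharp form of the K\L R conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

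\begin{document}
\maketitle

\begin{abstract}
Replace each vertex of a fixed graph $H$ by $n$ vertices and each edge by a random bipartite graph with $m$ edges. We bound the probability that all these bipartite graphs are $\eps$-regular and yet the number of copies of $H$ falls short of its expectation by a $\delta$-fraction. For all $n$, $m$ and $\eps \le c\delta^3$, this probability is at most $\exp(-c\min\{\delta^2\Phi_2, \delta m\log(1/\eps)\})$, where $\Phi_2$ is the smallest expected count of a subgraph of $H$ with at least two edges. If $H$ contains a cycle and $\delta$ is fixed, the exponent has the right order whenever $n^{2-1/m_2(H)} \le m \le \eps^{C}n^2$. This gives the K\L R conjecture, and its counting version posed by Gerke, Marciniszyn, and Steger, with optimal dependence of the constants on the failure probability. We also find the best possible counting constant for lower-regular graphs. The proofs use entropy.
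\end{abstract}

\section{Introduction}

The counting lemma, on which the regularity method rests, is false for sparse graphs. Kohayakawa, \L uczak, and R\"odl \cite{klr} conjectured that it fails only for a superexponentially small proportion of them, at least if one asks for a single copy of the target graph. Their conjecture is now a theorem. In this paper we determine how small that proportion is.

Throughout, $H$ is a fixed graph with $k$ edges, no isolated vertices, and maximum degree at least two (for matchings there is nothing to prove). We identify graphs with their edge sets, and for $J \subseteq H$ we write $V(J)$ for the set of vertices covered by $J$ and $v(J)$ for its size. Take disjoint $n$-element sets $V_a$, $a \in V(H)$. For $e = ab \in H$ put $\Omega_e = V_a \times V_b$, and let $K_n^H$ be the union of these complete bipartite graphs. The family $\cG(H,n,m)$ consists of all $G \subseteq K_n^H$ having $m$ edges in each $\Omega_e$, and $\Hnm$ is a uniformly random member of it. A copy of $J$ is \emph{canonical} if it maps every $a \in V(J)$ into $V_a$. We let $Z_H$ count the canonical copies of $H$, and we set
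$$
  p = m/n^2, \qquad \mu_J = n^{v(J)}p^{|J|}, \qquad
  m_2(H) = \max\left\{ \frac{|J|-1}{v(J)-2} \colon J \subseteq H,\ |J| \ge 2 \right\}.
$$
Thus $\mu_H$ is the expectation of $Z_H$ in $\Hnm$.

\begin{definition}
A graph $G \in \cG(H,n,m)$ is \emph{$\eps$-regular} if, for all $ab \in H$ and all $A \subseteq V_a$, $A' \subseteq V_b$ of size at least $\eps n$, the density of $G$ in $A \times A'$ lies between $(1-\eps)p$ and $(1+\eps)p$. It is \emph{$(\eps,\lambda)$-lower-regular} if all these densities are at least $\lambda p$.
\end{definition}

The K\L R conjecture says that for each $\beta > 0$ there are $\eps, C > 0$ such that, for large $n$ and $m \ge Cn^{2-1/m_2(H)}$, the probability that $\Hnm$ is $\eps$-regular and has $Z_H = 0$ is at most $\beta^m$. Gerke, Marciniszyn, and Steger \cite{gms} conjectured the same with $Z_H \le (1-\delta)\mu_H$ in place of $Z_H = 0$, for any fixed $\delta > 0$. The earlier results closest to ours are the following.
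\begin{itemize}
  \item The K\L R conjecture was proved with hypergraph containers by Balogh, Morris, and Samotij \cite{bms} and by Saxton and Thomason \cite{st}. The latter obtained $\gamma\mu_H$ copies for some small $\gamma > 0$. Nenadov \cite{nenadov} gave an inductive proof of this weak counting version for $(\eps,\lambda)$-lower-regular graphs, with $\gamma = \gamma(H,\lambda,\beta)$.
  \item The counting conjecture was proved in \cite{gms} for cliques $K_r$ when $m \ge Cn^{2-1/(r-1)}$, and by Veeranonchai \cite{k4} for $K_4$. In \cite{nenadovdense}, Nenadov mentions an unpublished paper of his on the strong counting K\L R conjecture. We have not seen it, and we claim no priority for the qualitative statement.
  \item For subgraphs of a typical random graph, the full counting lemma is due to Conlon, Gowers, Samotij, and Schacht \cite{cgss} when $H$ is strictly $2$-balanced, and to Allen, B\"ottcher, Lada, and Mergoni Cecchelli \cite{ablm} in general (see also \cite{nenadovdense}).
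  \item With no regularity condition, lower tails of subgraph counts were reduced to variational problems by Kozma and Samotij \cite{ks} above the $2$-density threshold, and by Kwan and Pham \cite{kp} at the threshold for strictly $2$-balanced $H$. Forthcoming work of Kozma, Samotij, Shapira, and Wagner on $G_{n,m}$ is described in \cite{kp}.
\end{itemize}

Janson's inequality (see \cite{jlr}) bounds the probability that a random graph is $H$-free by $\exp(-\Omega(\min_J \mu_J))$, where $J$ runs over the non-empty subgraphs of $H$. In the range of the K\L R conjecture the minimum is $m$, attained by a single edge. We show that regularity multiplies this one term by $\log(1/\eps)$ and leaves the others as they are. Let
$$
  \Phi_2 = \min\{\mu_J \colon J \subseteq H,\ |J| \ge 2\}.
$$

\begin{theorem}\label{thm:upper}
For every $H$ there is $c > 0$ such that, for all $n$, all $1 \le m \le n^2$, all $\delta \in (0,1]$ and all $0 < \eps \le c\delta^3$,
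$$
  \Pr\big[\Hnm \text{ is $\eps$-regular and } Z_H \le (1-\delta)\mu_H\big]
  \le \exp\big(-c\min\{\delta^2\Phi_2,\ \delta m\log(1/\eps)\}\big).
$$
\end{theorem}

Here $\eps$ and $\delta$ may depend on $n$. For fixed $\delta$, neither term in the exponent can be improved by more than a constant factor.

\begin{theorem}\label{thm:lower}
For every $H$ containing a cycle there is $C > 0$ such that, if $0 < \eps \le 1/C$ and $n^{2-1/m_2(H)} \le m \le \eps^C n^2$, then
$$
  \Pr\big[\Hnm \text{ is $\eps$-regular and } Z_H = 0\big] \ge \exp\big(-C\min\{\Phi_2,\ m\log(1/\eps)\}\big).
$$
\end{theorem}

An upper bound on $m$ of this kind is needed, as the dense counting lemma applies once $p$ exceeds a small power of $\eps$.

To see what this means for the constants in the two conjectures, write $m = \kappa n^{2-1/m_2(H)}$. Then
\begin{equation}\label{eq:kappa}
  \mu_J/m = \kappa^{|J|-1}\, n^{v(J)-2-(|J|-1)/m_2(H)},
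\end{equation}
so $\Phi_2 \ge \kappa m$ if $\kappa \ge 1$. Hence Theorem \ref{thm:upper} implies the counting conjecture for every $H$. Suppose that $H$ contains a cycle, and let $k_0$ be the least number of edges of a subgraph attaining $m_2(H)$. For fixed $\kappa \ge 1$ and large $n$ we have $\Phi_2 = \kappa^{k_0-1}m$. Therefore, for $\beta \le 1/2$, the counting conjecture holds with
$$
  \eps = \beta^{O(1/\delta)} \qquad\text{and}\qquad C = O\Big(\big(\delta^{-2}\log(1/\beta)\big)^{1/(k_0-1)}\Big).
$$
By Theorem \ref{thm:lower}, even the original K\L R conjecture requires $\eps \le \beta^{\Omega(1)}$ and $C = \Omega(\log(1/\beta)^{1/(k_0-1)})$ as $\beta \to 0$.

Our last result replaces the unspecified constant $\gamma$ of \cite[Theorem 1.2]{nenadov} by the best possible one. Define
$$
  \gamma(H,\lambda) = \sum_{\substack{J \subseteq H\\ J \text{ a matching}}} (1-\lambda)^{|J|}\lambda^{k-|J|},
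$$
where the empty matching is included. For instance, $\gamma(K_3,\lambda) = 3\lambda^2 - 2\lambda^3$.

\begin{theorem}\label{thm:gamma}
Let $\lambda, \delta \in (0,1)$ and $\gamma = \gamma(H,\lambda)$.
\begin{enumerate}[(a)]
  \item For every $\beta \in (0,1)$ there are $\eps, C > 0$ such that, if $m \ge Cn^{2-1/m_2(H)}$, then
  $$
    \Pr\big[\Hnm \text{ is $(\eps,\lambda)$-lower-regular and } Z_H \le (\gamma-\delta)\mu_H\big] \le \beta^m.
  $$
  \item With $\gamma+\delta$ in place of $\gamma-\delta$, this probability is at least $\beta_0^m$ for some $\beta_0 = \beta_0(H) > 0$, whenever $\eps > 0$ is fixed, $n \ll m \ll n^2$ and $n$ is large.
\end{enumerate}
\end{theorem}

If $m/n$ is large in terms of $\eps$ and $\lambda$, then $\Hnm$ is regular in both senses with high probability (Lemma \ref{lem:sample}). One may then condition on regularity, as is done in \cite{nenadov}, without affecting these statements.

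Theorems \ref{thm:upper} and \ref{thm:gamma}(a) are proved in Section \ref{sec:proof}. The constructions behind Theorems \ref{thm:lower} and \ref{thm:gamma}(b) are given in the appendix.

\section{Preliminaries}

Implicit constants depend only on $H$ unless stated otherwise, and logarithms are natural. Let $\cT_J$ be the set of the $n^{v(J)}$ canonical copies of $J$ in $K_n^H$. For $T \in \cT_J$, $e \in J$ and $I \subseteq J$, we write $T_e$ and $T_I$ for the corresponding edge and subgraph of $T$.

For $f \colon \Omega_e \to \mathbb R$, let $\av{f}$ be its average, and let
$$
  \|f\|_1 = \av{|f|}, \qquad \cut{f} = \max_{A,A'} \frac{1}{n^2}\Big|\sum_{x \in A \times A'} f(x)\Big|.
$$
For a function on all of $K_n^H$, both norms denote the maximum over $e \in H$. For such a function we also put
$$
  f[T] = \prod_{x \in T} f(x), \qquad \Lambda(J,f) = n^{-v(J)}\sum_{T \in \cT_J} f[T], \qquad f^{\le K} = f \cdot \one[f \le K].
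$$
If $G$ is $\eps$-regular then $\cut{\one_G/p - 1} \le 4\eps$, because a non-empty set of fewer than $\eps n$ vertices can be enlarged to one of size $\lceil \eps n\rceil \le 2\eps n$. Conversely, $\cut{\one_G/p - 1} \le \eps^3$ implies that $G$ is $\eps$-regular.

The next lemma follows from Hoeffding's inequality \cite{hoeffding}, which is also valid for sampling without replacement, and a union bound over the $4^n$ rectangles $A \times A'$.

\begin{lemma}\label{lem:sample}
\begin{enumerate}[(a)]
  \item If $Q \subseteq \Omega_e$ has size $dn^2 \ge m$ and $X$ is a uniformly random $m$-subset of $Q$, then $\cut{\one_X/p - \one_Q/d} \le 2\sqrt{n/m}$ with probability at least $1 - \exp(-n)$.
  \item If $X \subseteq \Omega_e$ has size $m$ and $X'$ retains each element of $X$ independently with probability $w \ge 1/2$, then $\E\cut{\one_{X'}/(wp) - \one_X/p} = O(\sqrt{n/m})$.
\end{enumerate}
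\end{lemma}

\subsection{Counting in truncated weighted graphs}

We shall meet regular weight functions $g$ which become bounded after a little of their mass is removed. The usual counting lemma would multiply the removed mass by a power of the bound, which we cannot afford. The following lemma avoids this loss by a second moment argument in the spirit of the densification of Conlon, Fox, and Zhao \cite{cfz}. A \emph{chord} of $J \subseteq H$ is an edge of $H \setminus J$ with both ends in $V(J)$, and $c(J)$ denotes the number of chords.

\begin{lemma}\label{lem:dense}
Let $g \colon K_n^H \to [0,\infty)$ and $K \ge 1$. Put $f = g^{\le K}$, $\alpha = K^{2k}\cut{g-1}$ and $\zeta = \alpha + \|g-f\|_1$. Then $1 - O(\zeta) \le \Lambda(J,f) \le 1 + O(\alpha)$ for all $J \subseteq H$. Moreover, there is $\cT^* \subseteq \cT_H$ such that $n^{-v(H)}\sum_{T \in \cT^*} f[T] \ge 1 - O(\zeta)$ and, for all $J \subseteq H$ and $Y \in \cT_J$,
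\begin{equation}\label{eq:spread}
  n^{-v(H)}\sum_{T \in \cT^* \colon T_J = Y} f[T] \le 2K^{c(J)}n^{-v(J)}f[Y].
\end{equation}
\end{lemma}
\begin{proof}
Extend the notation $\Lambda(F,f)$ to any simple graph $F$ with at most $2k$ edges and a given homomorphism to $H$, by averaging over all maps that send each vertex to the corresponding class $V_a$. Fix an edge of $F$ and the images of all vertices other than its two ends. The product of $f$ over the other edges is then a non-negative function of one end times a non-negative function of the other, and it is at most $K^{2k}$. Hence
\begin{equation}\label{eq:swap}
  \text{changing the weight of the fixed edge from $g$ to $1$ alters the average by at most $\alpha$.}
\end{equation}
Since $f \le g$, removing the edges one at a time gives $\Lambda(F,f) \le 1 + 2k\alpha$.

We prove the lower bound by induction on $|J|$, the case $J = \emptyset$ being trivial. Take $e \in J$, and for $x \in \Omega_e$ let $\phi(x)$ be the average of $f[T_{J - e}]$ over those $T \in \cT_J$ with $T_e = x$. Then $\av{\phi} = \Lambda(J-e,f) \ge 1 - O(\zeta)$. Also $\av{\phi^2} \le 1 + O(\alpha)$, as this is the density of two copies of $J - e$ glued at the ends of $e$. By \eqref{eq:swap},
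$$
  \av{g(\phi-1)^2} \le \av{\phi^2} - 2\av{\phi} + 1 + 4\alpha = O(\zeta).
$$
Using $\phi \le 2 + (\phi-1)^2$ and $0 \le g - f \le g$, we obtain
$$
  \Lambda(J,f) = \av{g\phi} - \av{(g-f)\phi} \ge \av{\phi} - \alpha - 2\|g-f\|_1 - \av{g(\phi-1)^2} \ge 1 - O(\zeta).
$$

For $W \subseteq V(H)$ and $T \in \cT_H$, let $\phi_W(T)$ be the average of $f[T'_{H \setminus H[W]}]$ over all $T' \in \cT_H$ which agree with $T$ on $W$. Let $\cT^*$ consist of those $T$ with $\phi_W(T) \le 2$ for every $W$. Taking $W = V(J)$ gives \eqref{eq:spread}. Since $z \le 2(z-1)^2$ for $z > 2$, the copies with $\phi_W > 2$ contribute to $\Lambda(H,f)$ at most
$$
  2n^{-v(H)}\sum_{T \in \cT_H} f[T_{H[W]}](\phi_W(T)-1)^2 = 2\big(\Lambda(H_W,f) - 2\Lambda(H,f) + \Lambda(H[W],f)\big) = O(\zeta),
$$
where $H_W$ consists of two copies of $H$ glued along $H[W]$.
\end{proof}

Here is the counterpart for lower-regular graphs.

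\begin{lemma}\label{lem:denselower}
For all $K_2 \ge K_1 \ge 1$ and $\tau > 0$ there is $N$ with the following property. Let $g \colon K_n^H \to [0,\infty)$, and let $g^*$ be a convex combination of functions $\one_G/p$, where each $G \in \cG(H,n,m)$ is $(\eps,\lambda)$-lower-regular. With $\alpha = \cut{g-g^*}$ and $\xi_i = \|g - g^{\le K_i}\|_1$, we have
$$
  \Lambda(H,g^{\le K_2}) \ge \gamma(H,\lambda) - \tau - O(\xi_1 + K_1^k\xi_2) - N(\alpha+\eps).
$$
\end{lemma}
\begin{proof}
Let $f = g^{\le K_2}$. The weak regularity lemma \cite{fk} gives partitions of the sets $V_a$, each into at most $P = P(H,K_2,\tau)$ parts, such that $\cut{f - \tilde f} \le \tau/(kK_2^k)$, where a tilde denotes averaging over products of parts. Replacing $f$ by $\tilde f$ one edge at a time shows that $\Lambda(H,f) \ge \Lambda(H,\tilde f) - \tau$.

The sum of $\lambda - g$ over any rectangle is at most $(\alpha+\eps)n^2$, so $\|(\lambda - \tilde g)_+\|_1 \le P^2(\alpha+\eps)$. Put $f_0 = \min\{\tilde f,\lambda\}$ and $f_1 = \min\{(\tilde f-\lambda)_+,K_1\}$. Then $\tilde f \ge f_0 + f_1$ and $\|\lambda - f_0\|_1 \le P^2(\alpha+\eps) + \xi_2$. Moreover, $f_1 + \lambda$ dominates the averaged version of $g^{\le K_1}$, so $\av{f_1} \ge 1 - \lambda - \alpha - \xi_1$ on each $\Omega_e$.

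Expand $\Lambda(H,f_0+f_1)$ into $2^k$ non-negative terms, and keep those in which the edges carrying $f_1$ form a matching $J$. In such a term, replacing $f_0$ by $\lambda$ changes the value by at most $kK_1^k\|\lambda-f_0\|_1$. The result factorises over $J$, and so it is at least $\lambda^{k-|J|}(1-\lambda)^{|J|} - k(\alpha+\xi_1)$.
\end{proof}

\subsection{The pinning lemma}\label{sec:pinning}

Let $D > 0$, let $\cB \subseteq \cG(H,n,m)$ satisfy $|\cB| \ge \exp(-D)|\cG(H,n,m)|$, and let $G$ be uniform in $\cB$. For $u \in (0,1)$, let $S_u$ contain each edge of $G$ independently with probability $u$. For $S, T \subseteq K_n^H$ define
$$
  \pi_u(S) = \Pr[S_u = S], \qquad q(T \mid S) = \Pr[T \subseteq G \setminus S \mid S \subseteq G],
$$
with $q(T \mid S) = 0$ if no graph in $\cB$ contains $S$. All graphs in $\cB$ have the same size, so conditioning on $S_u = S$ gives $G$ the same law as conditioning on $S \subseteq G$. For pairwise disjoint $S, T, T'$ we have
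\begin{equation}\label{eq:move}
  \pi_u(S \cup T) = \Big(\frac{u}{1-u}\Big)^{|T|}\pi_u(S)\,q(T \mid S), \qquad
  q(T \cup T' \mid S) = q(T \mid S)\,q(T' \mid S \cup T).
\end{equation}
For edges $x, y$ we abbreviate $\{x\}$ and $\{x,y\}$ to $x$ and $xy$, and we put
$$
  g_{u,S}(x) = \frac{q(x \mid S)}{(1-u)p}, \qquad
  \Delta(x,y \mid S) = \Big(\sqrt{q(xy \mid S)} - \sqrt{q(x \mid S)q(y \mid S)}\Big)^2.
$$

It is well known that revealing a random part of a random object makes most pairs of the remaining coordinates nearly independent \cite{montanari,rt}. We need a version of this \emph{pinning lemma} whose error is linear in $D$.

\begin{lemma}\label{lem:pin}
There is $t \in [1/4,1/2]$ such that the following holds for both $u = t$ and $u = t/2$.
\begin{enumerate}[(a)]
  \item $\E\sum_{x \in \Omega_i,\, y \in \Omega_j}\Delta(x,y \mid S_u) \le 16D$ for all distinct $i,j \in H$.
  \item $\E\|g_{u,S_u} - g_{u,S_u}^{\le K}\|_1 \le 8D/(m\log K)$ for all $K \ge 30$.
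  \item $\E\cut{g_{u,S_u} - g^*_{S_u}} = O(\sqrt{n/m})$, where $g^*_S = \E[\one_G/p \mid S \subseteq G]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Order each set $G \cap \Omega_e$ uniformly at random, independently. For $\bl \in \{0,\dots,m\}^H$, let $S(\bl)$ consist of the first $\ell_e$ edges of $G \cap \Omega_e$ for every $e$. With $\mathsf H$ denoting entropy and $\mathsf I$ mutual information, set
$$
  \Psi(\bl) = \sum_{e \in H}\log\binom{n^2}{\ell_e} - \mathsf H(S(\bl)).
$$
Then $\Psi \ge 0$ and $\Psi(m,\dots,m) \le D$. Let $X_i, X_i'$ be the edges of $G \cap \Omega_i$ in positions $\ell_i+1$ and $\ell_i+2$, and let $\partial_i$ denote the forward difference in $\ell_i$. Given $S(\bl)$, the order of its edges is uniform and independent of the later edges. The chain rule therefore gives, whenever the differences are defined,
\begin{align*}
  \partial_i\Psi(\bl) &= \log(n^2-\ell_i) - \mathsf H(X_i \mid S(\bl)),\\
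  \partial_j\partial_i\Psi(\bl) &= \mathsf I(X_i;X_j \mid S(\bl)) \qquad (j \ne i),\\
  \partial_i^2\Psi(\bl) &= \mathsf I(X_i;X_i' \mid S(\bl)) + \log\big(1 - 1/(n^2-\ell_i)\big).
\end{align*}
All three are non-negative. For the last one, note that given $S(\bl)$ the edges $X_i$ and $X_i'$ have the same law and are always distinct, whereas two independent samples from this law are distinct with probability at most $1 - 1/(n^2-\ell_i)$. The data processing inequality then bounds the mutual information from below as required.

Now let the $\ell_e$ be independent $\mathrm{Bin}(m,u)$ variables, so that $S(\bl)$ has the law of $S_u$, and let $\psi(u) = \E\Psi(\bl)$. Differentiating, and dropping the terms $\partial_i^2\Psi$ and the factors $1/(1-u) \ge 1$, we get
\begin{equation}\label{eq:derivatives}
  \psi'(u) \ge \sum_i \E\big[(m-\ell_i)\partial_i\Psi(\bl)\big], \qquad
  \psi''(u) \ge \sum_{i \ne j}\E\big[(m-\ell_i)(m-\ell_j)\partial_j\partial_i\Psi(\bl)\big],
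\end{equation}
where terms with a vanishing prefactor are read as zero. So $\psi$ is non-negative, non-decreasing and convex, with $\psi(1) \le D$. It follows that $0 \le \psi' \le 2D$ on $[0,1/2]$, and hence $\int_{1/4}^{1/2}(\psi''(t) + \psi''(t/2))\,dt \le 4D$. Choose $t$ with $\psi''(t) + \psi''(t/2) \le 16D$.

Given $S(\bl) = S$, the edge $X_i$ has law $q(x \mid S)/(m-\ell_i)$, and the pair $(X_i,X_j)$ has law $q(xy \mid S)/((m-\ell_i)(m-\ell_j))$. The relative entropy of a distribution $P$ with respect to $P'$ is at least $\sum(\sqrt P - \sqrt{P'})^2$, so (a) follows from \eqref{eq:derivatives}.

For (b), fix $\bl$ and write $p_i = (m-\ell_i)/(n^2-\ell_i) \le p$ and $q_x = q(x \mid S(\bl))$. Then
$$
  (m-\ell_i)\partial_i\Psi(\bl) = \E\sum_{x \in \Omega_i \setminus S(\bl)}\big(q_x\log(q_x/p_i) - q_x + p_i\big).
$$
Every summand is non-negative. If $q_x > (1-u)Kp$, the summand is at least $q_x(\log(K/2)-1) \ge \frac12 q_x\log K$. By \eqref{eq:derivatives}, the expected sum of these $q_x$ over all $i$ is at most $4D/\log K$. Dividing by $(1-u)m$ gives (b).

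Finally, $g_{u,S_u} - g^*_{S_u}$ is the conditional expectation of $\one_{G \setminus S_u}/((1-u)p) - \one_G/p$ given $S_u$. Thus (c) follows from Jensen's inequality and Lemma \ref{lem:sample}(b).
\end{proof}

\section{K\L R conjecture via entropy}\label{sec:proof}

We take $\cB$ to be the family of counterexamples and show that, unless $D$ is large, its average member has too many copies of $H$. After $S_t$ is revealed, the function $g_{t,S_t}$ serves as a dense model of $G$. By Lemma \ref{lem:pin} it is regular and nearly bounded, so it contains the right number of copies. What has to be shown is that the edges of a typical such copy appear in $G$ almost independently. This strategy is that of Kozma and Samotij \cite{ks}. Conditional marginals are also used to build containers by Campos and Samotij \cite{cs}. The difficulty here is that our model takes values as large as a power of $1/\eps$, while we may lose only a constant factor.

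Keep the notation of Section \ref{sec:pinning}, fix $t$ as in Lemma \ref{lem:pin}, and let $s = t/2$. Given $K \ge 30$, write $f_{u,S} = g_{u,S}^{\le K}$ and
$$
  \omega_J(S,Y) = \pi_t(S)\,n^{-v(J)}f_{t,S}[Y] \qquad (J \subseteq H,\ Y \in \cT_J).
$$
Both upper bounds follow from the next statement.

\begin{theorem}\label{thm:main}
Let $B, M \ge 1$, and let $\nu$ be a non-negative function on the pairs $(S,T)$ with $S \subseteq K_n^H$ and $T \in \cT_H$, of total mass $|\nu|$. Suppose that
\begin{enumerate}[(i)]
  \item $\nu \le \omega_H$;
  \item $\sum_{T \colon T_J = Y}\nu(S,T) \le BK^{c(J)}\omega_J(S,Y)$ for all $S$, all $J \subseteq H$ and all $Y \in \cT_J$;
  \item $pK^{2k} \le M$, and $\E\Lambda(J,f_{s,S_s}) \le M$ for all $J \subseteq H$.
\end{enumerate}
Then, with an implicit constant depending only on $H$ and $B$,
$$
  \frac{\E Z_H(G)}{\mu_H} \ge |\nu| - O(\eta), \qquad\text{where}\quad \eta = M\sqrt{\frac{D}{\Phi_2}} + \frac{D}{m\log K}.
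$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\cB$ be the family of $\eps$-regular graphs with $Z_H \le (1-\delta)\mu_H$. We may assume that it is non-empty. Let $D = \log(|\cG(H,n,m)|/|\cB|)$, which is positive because $Z_H$ has mean $\mu_H$ on $\cG(H,n,m)$. Put $K = \eps^{-1/(16k^2)}$, so $K \ge 30$ if $c$ is small.

If $p > K^{-2k}$, apply Lemma \ref{lem:dense} to $\one_G/p$ for some $G \in \cB$, with $1/p$ in place of $K$. This gives $Z_H/\mu_H \ge 1 - O(\eps^{3/4}) > 1-\delta$, a contradiction. So $p \le K^{-2k} \le 1/2$.

Next, for $G \in \cB$ and $ab \in H$, the $\lceil \eps n\rceil$ vertices of $V_a$ with fewest neighbours in $V_b$ together have at most $\lceil \eps n\rceil pn$ neighbours there. By regularity they have more than $(1-\eps)n$. Thus $\lceil \eps n\rceil p > 1/2$, which forces $\eps n > 1$ and then $n/m < 4\eps$. Since $\cut{g^*_{S_u} - 1} \le 4\eps$ by convexity, Lemma \ref{lem:pin}(c) yields
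$$
  K^{2k}\,\E\cut{g_{u,S_u}-1} = O(K^{2k}\sqrt\eps) = O(\eps^{1/3}) \qquad\text{for } u \in \{s,t\}.
$$

Let $\cT^*(S)$ be given by Lemma \ref{lem:dense} applied to $g_{t,S}$, and let $\nu(S,T) = \omega_H(S,T)\one[T \in \cT^*(S)]$. By Lemma \ref{lem:dense}, the hypotheses of Theorem \ref{thm:main} hold with $B = M = 2$. By the same lemma and Lemma \ref{lem:pin}(b), we have $|\nu| \ge 1 - O(\eps^{1/3} + D/(m\log K))$. As $\E Z_H(G) \le (1-\delta)\mu_H$, we conclude that
$$
  \delta = O\bigg(\eps^{1/3} + \sqrt{\frac{D}{\Phi_2}} + \frac{D}{m\log(1/\eps)}\bigg).
$$
For small $c$ the first term contributes at most $\delta/2$. Hence $D = \Omega(\delta^2\Phi_2)$ or $D = \Omega(\delta m\log(1/\eps))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(a)]
Suppose that the family $\cB$ of graphs in question has more than $\beta^m|\cG(H,n,m)|$ members, and take $D = m\log(1/\beta)$. For $C \ge 1$ we have $\Phi_2 \ge Cm$ and $m \ge Cn$. Choose constants $30 \le K_1 \le K_2 \le K$, each large in terms of $H, \beta, \delta$ and the preceding ones, and then choose $\eps$ small and $C$ large. Let
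$$
  \nu(S,T) = \pi_t(S)\,n^{-v(H)}g_{t,S}^{\le K_2}[T].
$$
Lemma \ref{lem:denselower} with $\tau = \delta/4$, together with Lemma \ref{lem:pin}(b) and (c), gives $|\nu| \ge \gamma - \delta/2$. The hypotheses of Theorem \ref{thm:main} hold with $B = K_2^k$ and $M = K^{2k}$, simply because the weights are bounded. Moreover,
$$
  \eta \le K^{2k}\sqrt{\log(1/\beta)/C} + \log(1/\beta)/\log K.
$$
Since $K$ and $C$ were chosen after $B$, we obtain $\E Z_H(G) > (\gamma-\delta)\mu_H$, a contradiction.
\end{proof}

We now describe the proof of Theorem \ref{thm:main}. Suppose that every proper subset of a copy $T$ is nearly independent given $S$, but $T$ itself is not. Then two edges $x,y \in T$ are correlated given $U = S \cup (T \setminus \{x,y\})$, and the pinning lemma says that such triples $(U,x,y)$ are rare. However, one triple may be responsible for many copies $T$, so we must bound the number of copies through $x$ and $y$. This is an upper tail problem. The R\"odl--Ruci\'nski deletion method, which deals with such overlaps in \cite{nenadov,nenadovdense}, would lose a factor exponential in $D/m$.

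Instead, we count only \emph{tame} copies, meaning those which are not much more likely than the model predicts. These are few by definition. We test tameness on a random half of $S$, which makes it stable under removing a few edges from $S$. To show that most copies are tame we again have to share a triple $(U,x,y)$ among many copies, but now that we average over subsets of $U$, Parseval's identity does this at no cost.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We write $\lesssim$ for an inequality up to a factor depending only on $H$ and $B$, and $\nu[\phi] = \sum\nu(S,T)\phi(S,T)$. By (ii) with $J = \emptyset$ we have $|\nu| \le B$, so we may assume $\eta \le 1$. We only consider pairs $(S,T)$ in the support of $\nu$. For these, $q(x \mid S) > 0$ for all $x \in T$, and in particular $S \cap T = \emptyset$.

Put $K_J = K^{c(J)} \le K^k$. If $I$ has a chord $e$, then $p\mu_I = \mu_{I+e} \ge \Phi_2$. So, by (iii),
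\begin{equation}\label{eq:chord}
  K^{2k}/\mu_I \le M/\Phi_2 \qquad\text{whenever } c(I) > 0.
\end{equation}

For a set $S$, let $S^\circ$ be a uniformly random subset of $S$. For every $Y \subseteq K_n^H$ and every function $\phi \ge 0$,
\begin{equation}\label{eq:down}
  \sum_S \pi_t(S)\,q(Y \mid S)\,\E\phi(S^\circ) \le \sum_W \pi_s(W)\,q(Y \mid W)\,\phi(W).
\end{equation}
Indeed, under the coupling $S_s = S_t^\circ$, the two sides are the expectations of $\one[Y \subseteq G \setminus S_t]\phi(S_s)$ and $\one[Y \subseteq G \setminus S_s]\phi(S_s)$.

Let $\chi_{xy}(W)$ be the indicator of the event $q(xy \mid W) > 4q(x \mid W)q(y \mid W)$. For $J \subseteq H$ and distinct $i,j \in J$, define
$$
  \rho_J(S,T) = \frac{q(T_J \mid S)}{\prod_{x \in T_J}q(x \mid S)}, \qquad
  A_J^{ij}(S,T) = \E\,\chi_{T_iT_j}\big(S^\circ \cup T_{J \setminus \{i,j\}}\big).
$$
We prove by induction on $|J|$ that
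\begin{equation}\label{eq:induction}
  \nu\big[\min\{1,|\rho_J-1|\}\big] \lesssim \eta \qquad\text{and}\qquad
  \nu\big[(A_J^{ij})^2\big] \lesssim \eta \quad\text{for all distinct } i,j \in J.
\end{equation}
This suffices. The expected number of canonical copies of $H$ in $G \setminus S_t$ is $(1-t)^k\E Z_H(G)$, so (i) and \eqref{eq:induction} give
$$
  \frac{\E Z_H(G)}{\mu_H} = \sum_{S}\sum_{T \in \cT_H}\frac{\pi_t(S)q(T \mid S)}{(1-t)^k\mu_H} \ge \nu[\rho_H] \ge |\nu| - O(\eta).
$$

For $|J| \le 1$ we have $\rho_J = 1$ and there is nothing to prove. Let $|J| \ge 2$, and assume \eqref{eq:induction} for all proper subgraphs of $J$. Let $\cE$ be the set of pairs $(S,T)$ with $1/2 \le \rho_I \le 2$ for all $I \subsetneq J$. Its complement has mass $\lesssim \eta$.

Given distinct $i,j \in J$, we use the notation
$$
  R = J \setminus \{i,j\}, \qquad x = T_i, \qquad y = T_j, \qquad U = S \cup T_R.
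$$
On $\cE$, the identities \eqref{eq:move} give
$$
  \pi_t(U)q(x \mid U)q(y \mid U) = \Big(\frac{t}{1-t}\Big)^{|R|}\,\frac{\rho_{J-i}\,\rho_{J-j}}{\rho_R}\,\pi_t(S)\prod_{z \in T_J}q(z \mid S) \gtrsim \mu_J\,\omega_J(S,T_J).
$$
Membership in $\cE$ depends only on $(S,T_J)$, and this pair is determined by $(U,T_J)$. Hence (ii) implies that, for every function $\phi \ge 0$,
\begin{equation}\label{eq:push}
  \nu\big[\one_\cE\,\phi(U,T_J)\big] \lesssim \frac{K_J}{\mu_J}\sum_U\pi_t(U)\sum_{x \in \Omega_i,\,y \in \Omega_j}q(x \mid U)q(y \mid U)\sum_{Y \in \cT(U,x,y)}\phi(U,Y),
\end{equation}
where $\cT(U,x,y) = \{Y \in \cT_J \colon Y_i = x,\ Y_j = y,\ Y_R \subseteq U\}$.

The induction step rests on three claims, which are proved at the end. The first one is the second half of \eqref{eq:induction}.

\begin{claim}\label{cl:parseval}
$\nu[(A_J^{ij})^2] \lesssim \eta$ for all distinct $i,j \in J$.
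\end{claim}

Call $Y \in \cT_J$ \emph{tame for $W$} if $q(Y \mid W) \le 4^{k^2}p^{|J|}f_{s,W}[Y]$. Let $w(S,Y)$ be the probability that $Y$ is not tame for $S^\circ$, and let $\theta = 2^{-k-1}$.

\begin{claim}\label{cl:tame}
The pairs $(S,T)$ with $w(S,T_J) > \theta$ have mass $\lesssim \eta$.
\end{claim}

Let $\deg(U,x,y)$ be the number of $Y \in \cT(U,x,y)$ with $w(U \setminus Y_R,Y) \le \theta$.

\begin{claim}\label{cl:degree}
For all distinct $i,j \in J$,
$$
  \nu\big[\one_\cE\deg(U,x,y)\big] \lesssim M\sum_{\{i,j\} \subseteq I \subseteq J}\frac{K_I\,\mu_J}{\mu_I}.
$$
\end{claim}

We now choose $i$ and $j$. If $J$ has a chord $ab$, let $i \in J$ contain $a$ and let $j \in J$ contain $b$. These edges are distinct, and $ab$ is a chord of every $I$ with $\{i,j\} \subseteq I \subseteq J$. If $J$ has no chord, choose $i \ne j$ arbitrarily. In both cases, each such $I$ either has a chord or satisfies $K_I = K_J = 1$. By \eqref{eq:chord} and the definition of $\Phi_2$,
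\begin{equation}\label{eq:choice}
  K_IK_J/\mu_I \le M/\Phi_2 \qquad\text{for all } \{i,j\} \subseteq I \subseteq J.
\end{equation}

Let $\cE'$ be the part of $\cE$ on which $w(S,T_J) \le \theta$. On $\cE'$ we have $\deg(U,x,y) \ge 1$, and the ratio $r = q(xy \mid U)/(q(x \mid U)q(y \mid U))$ is well defined. Apply \eqref{eq:push} with $\phi$ equal to $(\sqrt r-1)^2/\deg(U,x,y)$ on the copies counted by $\deg(U,x,y)$, and equal to zero on the others. By Lemma \ref{lem:pin}(a),
$$
  \nu\bigg[\one_{\cE'}\frac{(\sqrt r-1)^2}{\deg(U,x,y)}\bigg] \lesssim \frac{K_J}{\mu_J}\sum_U\pi_t(U)\sum_{x,y}\Delta(x,y \mid U) \lesssim \frac{K_JD}{\mu_J}.
$$
The Cauchy--Schwarz inequality, Claim \ref{cl:degree} and \eqref{eq:choice} now give
$$
  \nu\big[\one_{\cE'}|\sqrt r-1|\big]^2 \lesssim MD\sum_{\{i,j\} \subseteq I \subseteq J}\frac{K_IK_J}{\mu_I} \lesssim \frac{M^2D}{\Phi_2} \le \eta^2.
$$
By \eqref{eq:move} we have $\rho_J = r\rho_{J-i}\rho_{J-j}/\rho_R$. Hence, on $\cE'$,
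$$
  \min\{1,|\rho_J-1|\} \lesssim |\sqrt r-1| + \sum_{I \subsetneq J}\min\{1,|\rho_I-1|\}.
$$
The complement of $\cE'$ has mass $\lesssim \eta$ by Claim \ref{cl:tame}, so the first half of \eqref{eq:induction} follows. We turn to the claims.

\begin{proof}[Proof of Claim \ref{cl:parseval}]
For $Q \subseteq U$, consider the Fourier coefficient
$$
  \hat\chi_{U,x,y}(Q) = \E\big[\chi_{xy}(U^\circ)(-1)^{|Q \setminus U^\circ|}\big].
$$
As $\chi_{xy}$ is an indicator, Parseval's identity reads $\sum_{Q \subseteq U}\hat\chi_{U,x,y}(Q)^2 = \E\chi_{xy}(U^\circ)$. For $U = S \cup T_R$, conditioning on $U^\circ \cap T_R$ shows that
$$
  2^{|R|}\hat\chi_{U,x,y}(T_R) = \sum_{\{i,j\} \subseteq I \subseteq J}(-1)^{|J \setminus I|}A_I^{ij}(S,T).
$$
By the induction hypothesis, and since $A_J^{ij} \le 1$, it is therefore enough to show that $\nu[\one_\cE\,\hat\chi_{U,x,y}(T_R)^2] \lesssim \eta$. Distinct $Y \in \cT(U,x,y)$ have distinct sets $Y_R$, so \eqref{eq:push} and Parseval's identity give
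$$
  \nu\big[\one_\cE\,\hat\chi_{U,x,y}(T_R)^2\big] \lesssim \frac{K_J}{\mu_J}\sum_U\pi_t(U)\sum_{x,y}q(x \mid U)q(y \mid U)\,\E\chi_{xy}(U^\circ).
$$
Use $q(x \mid U)q(y \mid U) \le 2\Delta(x,y \mid U) + 2q(xy \mid U)$. By Lemma \ref{lem:pin}(a), the first term contributes at most $32D$ to the double sum. By \eqref{eq:down}, the second contributes at most
$$
  2\sum_W\pi_s(W)\sum_{x,y}q(xy \mid W)\chi_{xy}(W) \le 8\sum_W\pi_s(W)\sum_{x,y}\Delta(x,y \mid W) \le 128D.
$$
Finally, $K_JD/\mu_J \le MD/\Phi_2 \le \eta$, where we use \eqref{eq:chord} if $J$ has a chord.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:tame}]
Let $Y \in \cT_J$ have edges $y_1,\dots,y_{|J|}$, and put $W_l = W \cup \{y_1,\dots,y_{l-1}\}$. If $q(Y \mid W) = 0$ then $Y$ is tame for $W$. Otherwise, \eqref{eq:move} and telescoping give
$$
  q(Y \mid W) = \prod_l q(y_l \mid W)\prod_{l < l'}\frac{q(y_ly_{l'} \mid W_l)}{q(y_l \mid W_l)\,q(y_{l'} \mid W_l)}.
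$$
So $Y$ is tame for $W$ unless $\chi_{y_ly_{l'}}(W_l) = 1$ for some $l < l'$, or $g_{s,W}(y_l) > K$ for some $l$. It follows that
$$
  w(S,T_J) \le \sum_{I \subseteq J}\ \sum_{\text{distinct } i,j \in I}A_I^{ij}(S,T) + \sum_{e \in J}\Pr[g_{s,S^\circ}(T_e) > K].
$$
A single edge has no chords. Thus (ii), \eqref{eq:down} and Lemma \ref{lem:pin}(b) give
$$
  \nu\big[\Pr[g_{s,S^\circ}(T_e) > K]\big] \lesssim \frac1m\sum_W\pi_s(W)\sum_{x \in \Omega_e}q(x \mid W)\one[g_{s,W}(x) > K] \lesssim \frac{D}{m\log K} \le \eta.
$$
We also have $\nu[(A_I^{ij})^2] \lesssim \eta$ for all $I \subseteq J$, by the induction hypothesis and Claim \ref{cl:parseval}. Markov's inequality, applied to each term, completes the proof.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:degree}]
Suppose that $Y$ is counted by $\deg(U,x,y)$, where $U = S \cup T_R$, and let $I = \{e \in J \colon Y_e = T_e\}$. Then $i,j \in I$ and $Y_{J \setminus I} \subseteq S$, and $U \setminus Y_R$ is the disjoint union of $S \setminus Y$ and $T_{J \setminus I}$. A uniformly random subset of $U \setminus Y_R$ misses $T_{J \setminus I}$ with probability at least $2^{-k}$, and conditionally on this it is a uniformly random subset of $S \setminus Y$. Hence $w(S \setminus Y,Y) \le 2^k\theta = 1/2$. This shows that
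$$
  \deg(U,x,y) \le \sum_{\{i,j\} \subseteq I \subseteq J}d_I(S,T_I),
$$
where $d_I(S,X)$ is the number of $Y \in \cT_J$ with $Y_I = X$, $Y_{J \setminus I} \subseteq S$ and $w(S \setminus Y,Y) \le 1/2$.

For $I = J$ we have $\nu[d_J] \le |\nu| \le B$. For $I \subsetneq J$, the bound $\rho_I \ge 1/2$ on $\cE$ and (ii) give
$$
  \nu[\one_\cE\,d_I] \lesssim \frac{K_I}{\mu_I}\sum_S\sum_{X \in \cT_I}\pi_t(S)\,q(X \mid S)\,d_I(S,X).
$$
Consider a non-zero term and a copy $Y$ counted in it, and put $S' = S \setminus Y$. Then $S = S' \cup Y_{J \setminus I}$, so $(S',Y)$ determines $(S,X)$. By \eqref{eq:move} and $t \le 1/2$, we have $\pi_t(S)q(X \mid S) \le \pi_t(S')q(Y \mid S')$. The double sum is therefore at most
\begin{align*}
  2\sum_{Y \in \cT_J}\sum_{S'}\pi_t(S')\,q(Y \mid S')\big(1 - w(S',Y)\big)
  &\le 2\sum_{Y \in \cT_J}\sum_W\pi_s(W)\,q(Y \mid W)\,\one[Y \text{ is tame for } W]\\
  &\le 2\cdot 4^{k^2}\mu_J\,\E\Lambda(J,f_{s,S_s}) \lesssim M\mu_J,
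\end{align*}
by \eqref{eq:down}, the definition of tameness, and (iii).
\end{proof}

With the claims established, the induction is complete.
\end{proof}

\section{Concluding remarks}

Like the result of \cite{nenadov}, Theorem \ref{thm:gamma}(a) survives the deletion of any $\xi m$ edges, for small enough $\xi > 0$. To see this, take $\lambda'$ slightly below $\lambda$, and delete further edges so that exactly $m' = m - \lfloor \xi m\rfloor$ remain in each pair. If $\xi \le (\lambda-\lambda')\eps^2$, the resulting graph is $(\eps,\lambda')$-lower-regular. Now apply the theorem with $\lambda'$, $m'$ and smaller $\beta$ and $\delta$, and take a union bound over the at most $2^{km}$ ways of deleting.

Two questions are left open. First, Theorem \ref{thm:lower} shows that Theorem \ref{thm:upper} is sharp for fixed $\delta$, but we have not shown that the dependence on $\delta$ is optimal. Second, the proof of Lemma \ref{lem:denselower} does not give a polynomial relation between $\eps$ and $\beta$. We do not know whether such a relation holds for $(\eps,\lambda)$-lower-regular graphs with fixed $\lambda < 1$, even if only one copy of $H$ is required.

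\appendix
\section{Proofs of Theorems \ref{thm:lower} and \ref{thm:gamma}(b)}

We use the following consequence of the standard bounds on binomial coefficients:
\begin{equation}\label{eq:binom}
  \binom{dn^2}{m} \ge \Big(\frac{dn^2}{m}\Big)^m \ge \Big(\frac d3\Big)^m\binom{n^2}{m} \qquad\text{if } dn^2 \ge m.
\end{equation}

Suppose that $H$ contains a cycle, so that $m_2(H) > 1$, and that $m \ge n^{2-1/m_2(H)}$. Let $F \subseteq H$ have the fewest edges among the subgraphs attaining $m_2(H)$. Then $F$ contains a cycle. By \eqref{eq:kappa}, it minimises $\mu_J$ among the subgraphs attaining $m_2(H)$, and there is a constant $0 < \sigma \le 1/(2m_2(H))$ such that
\begin{equation}\label{eq:gap}
  \mu_J \ge n^{2\sigma}m \qquad\text{for every $J \subseteq H$ with $|J| \ge 2$ which does not attain $m_2(H)$.}
\end{equation}

\begin{lemma}\label{lem:poisson}
There is $C_1 = C_1(H)$ such that the following holds. If $\eps \le 1/C_1$, $n \ge \eps^{-C_1}$, $m \ge n^{2-1/m_2(H)}$ and $\mu_F \le 2^{-k}m\log(1/\eps)$, then $\Hnm$ is $\eps$-regular and has $Z_H = 0$ with probability at least $\exp(-C_1\mu_F)$.
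\end{lemma}
\begin{proof}
Put $L = 2^{|F|-1}\mu_F/m$, so that $1 \le L \le \log(1/\eps) \le \log n$. By \eqref{eq:kappa} we have $p \le n^{-1/m_2(H)}\log n \le \eps/2$. Fix an edge $h$ on a cycle of $F$. Let $\Gamma$ contain each edge of $K_n^H \setminus \Omega_h$ independently with probability $2p$. Let $Q$ be the set of those $x \in \Omega_h$ for which $\Gamma + x$ contains no canonical copy of $F$.

Fix $r \le 4$ distinct elements of $\Omega_h$. They all lie in $Q$ exactly when $\Gamma$ contains none of $rn^{v(F)-2}$ distinct copies of $F - h$, and the expected number of these copies in $\Gamma$ is $rL$. By Harris's inequality, the probability of this event is at least $\exp(-rL(1+2p))$. By Janson's inequality \cite{jlr}, it is at most $\exp(-rL + \Sigma)$, where $\Sigma$ is the expected number of pairs of distinct such copies in $\Gamma$ that share an edge. The pairs whose common edges correspond to $\emptyset \ne I \subsetneq F - h$ contribute $O(L^2m/\mu_{I+h})$, so $\Sigma = O(n^{-\sigma})$ by \eqref{eq:gap}. The probability is therefore $(1 + O(n^{-\sigma}))\exp(-rL)$.

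Let $X = \exp(L)\one_Q - 1$, so $|X| \le 1/\eps$. By the previous paragraph, the product of $X$ over the edges of any $4$-cycle in $\Omega_h$ has expectation $O(n^{-\sigma})$. Two applications of the Cauchy--Schwarz inequality give
$$
  \E\cut{X}^4 \le n^{-4}\sum_{a,a',b,b'}\E\big[X(a,b)X(a,b')X(a',b)X(a',b')\big] = O(n^{-\sigma} + \eps^{-4}/n),
$$
which is at most $\eps^{20}$ if $C_1$ is large. So $\cut{X} \le \eps^4$ with probability at least $1 - \eps^4$. In that case $d = |Q|/n^2$ satisfies
\begin{equation}\label{eq:open}
  d \ge \exp(-L)/2 \ge p \qquad\text{and}\qquad \cut{\one_Q/d - 1} \le 3\eps^4.
\end{equation}

With high probability $\Gamma$ has at least $m$ edges in each $\Omega_e$, $e \ne h$. We can thus couple it with $G' = \Hnm \setminus \Omega_h$ so that $G' \subseteq \Gamma$ with high probability. Note that $\sqrt{n/m} \le \eps^4$ for large $C_1$. By Lemma \ref{lem:sample}(a), at least half of all choices of $G'$ are $\eps$-regular in every pair $e \ne h$ and admit a set $Q$ as in \eqref{eq:open} for which $G' \cup Q$ has no canonical copy of $F$. By the same lemma, at least half of the $m$-subsets of such a $Q$ are $\eps$-regular. By \eqref{eq:binom}, the required probability is at least $\frac14(\exp(-L)/6)^m = \exp(-O(\mu_F))$.
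\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The assumptions imply $n \ge \eps^{-C}$ and, for large $C$, also $\sqrt{n/m} \le \eps^4$. If $\Phi_2 \le 2^{-k}m\log(1/\eps)$, then \eqref{eq:gap} shows that $\Phi_2 = \mu_F$, and Lemma \ref{lem:poisson} applies. It is therefore enough to prove the lower bound $\eps^{O(m)}$. For this we follow \L uczak's blow-up construction (see \cite[Example 3.10]{gs}).

Let $n_0 = \lceil \eps^{-4C_1}\rceil$ and $m_0 = \lceil n_0^{2-1/m_2(H)}\rceil$. For these parameters $\mu_F \le 2^km_0$, so Lemma \ref{lem:poisson} provides an $\eps^4$-regular graph $G_0 \in \cG(H,n_0,m_0)$ with no canonical copy of $H$. Split each $V_a$ into $n_0$ parts of size at most $2n/n_0$, indexed by the corresponding vertices of $G_0$. Let $Q_e \subseteq \Omega_e$ be the union of the complete bipartite graphs between parts that are adjacent in $G_0$. The union of the $Q_e$ has no canonical copy of $H$, and the regularity of $G_0$ gives
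$$
  |Q_e \cap (A \times A')| = \frac{m_0}{n_0^2}\big(|A||A'| + O(\eps^4n^2)\big) \qquad\text{for all } A, A'.
$$
So $d_e = |Q_e|/n^2$ satisfies $d_e \ge 1/(2n_0) \ge p$ and $\cut{\one_{Q_e}/d_e - 1} = O(\eps^4)$. By Lemma \ref{lem:sample}(a), at least half of the $m$-subsets of $Q_e$ are $\eps$-regular. By \eqref{eq:binom}, the required probability is at least $2^{-k}(6n_0)^{-km} = \eps^{O(m)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(b)]
Here $H$ need not contain a cycle. Choose $\lambda' \in (\lambda,1)$ with $\gamma(H,\lambda') < \gamma + \delta/2$. In each $V_a$ take disjoint sets $U_{a,e}$ of size $\lfloor n/k\rfloor$, one for each edge $e$ containing $a$. For $e = ab$ let $Q_e = U_{a,e} \times U_{b,e}$. Independently for each $e$, choose $\lceil \lambda'p(n^2 - |Q_e|)\rceil$ edges uniformly from $\Omega_e \setminus Q_e$, and choose the rest of the $m$ edges uniformly from $Q_e$. This is possible because $m \ll n^2$. An edge $x \in \Omega_e$ is chosen with probability
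$$
  (1+o(1))\,p\,\Big(\lambda' + (1-\lambda')\frac{n^2}{|Q_e|}\one_{Q_e}(x)\Big).
$$
By Lemma \ref{lem:sample}(a), applied to both parts of each pair, the resulting graph is $(\eps,\lambda)$-lower-regular with high probability.

Expand the product of these probabilities over a copy of $H$. Since the sets $U_{a,e}$ are disjoint, a term vanishes unless the edges contributing the second summand form a matching. Hence $\E Z_H = (\gamma(H,\lambda') + o(1))\mu_H$, and by Markov's inequality a proportion of the outcomes bounded away from zero have $Z_H \le (\gamma+\delta)\mu_H$. All outcomes are equally likely. As $n^2/(4k^2) \le |Q_e| \le n^2/2$, their number is at least
$$
  \prod_{e \in H}\Big(\frac{|Q_e|}{m}\Big)^m \ge (12k^2)^{-km}\binom{n^2}{m}^k.
$$
We may therefore take $\beta_0 = (12k^2)^{-k}/2$.
\end{proof}

\end{document}
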